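# Distance-constrained matchings and job interval selection: beyond $e/(e-1)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the *job interval selection problem*, every job has a finite list of intervals, and we look for the largest number of pairwise disjoint intervals that belong to different jobs. It contains the unweighted $d$-distance matching problem, even if every edge has a distance of its own. Since 2001, the best known approximation ratio has been $\frac{e}{e-1}+\varepsilon\approx1.582$.

We give a deterministic polynomial-time $(\frac32+\varepsilon)$-approximation algorithm. The guarantee extends to subtrees of a tree in place of intervals, and to unweighted throughput maximization on unrelated machines with arbitrary time windows. The algorithm is a local search with exchanges of logarithmic size. We show that its analysis is tight, and that exchanges of constant size cannot beat the ratio $2$.

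For the unweighted $d$-distance $b$-matching problem, we improve the ratio from $\frac32+\varepsilon$ to $\frac43+\varepsilon$, and the new bound also holds in the cyclic case. For unweighted independent sets in $2$-interval graphs, we improve the ratio from $4$ to $3+\varepsilon$.

## 1 Introduction

This paper studies the approximability of distance-constrained matchings and of the scheduling problem behind them. Let $G=(S,T;E)$ be a bipartite graph with $S=\{s_1,\dots,s_n\}$, let $d$ be a positive integer, and let $b$ assign a degree bound to every node. Following Madarasi [18, 19], a *$d$-distance $b$-matching* is an edge set with at most $b(v)$ edges at each node $v$, in which any two edges $s_it,s_jt$ satisfy $|i-j|\ge d$. In the *cyclic* version, $|i-j|$ is replaced with $\min\{|i-j|,n-|i-j|\}$. If $b=1$ on $S$ and $b=\infty$ on $T$, we speak of a *$d$-distance matching*.

One may think of $S$ as requests arriving on consecutive days, and of $T$ as workers who need $d$ days for a request. In practice, the time needed depends on both the request and the worker, and a request may have several possible dates. This leads to the *job interval selection problem* (JISP). Its input is a finite family of closed intervals, each labeled with a job. The task is to select as many pairwise disjoint intervals with distinct jobs as possible.

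To obtain $d$-distance matchings as a special case, place the time lines of the workers one after the other. The edge $s_it$ becomes the interval $[i,i+d-1]$ of job $s_i$ on the time line of $t$. Here $d$ may also depend on the edge.

**Previous work.** Madarasi introduced the $d$-distance matching problem and gave a $(\frac32+\varepsilon)$-approximation algorithm for the unweighted case [18]. In [19], he noted that this algorithm extends to $b$-matchings and proved that the unweighted problem is APX-hard. He also obtained the ratio $2-\frac2d$ for the weighted problem with $d\ge2$ and $b=\infty$ on $T$. These algorithms rely on the distances being uniform.

Spieksma [22] proved that JISP is APX-hard and that a greedy algorithm has ratio $2$. This ratio can also be achieved with weights [3]. Chuzhoy, Ostrovsky and Rabani [9] obtained the ratio $\frac e{e-1}+\varepsilon$ for unweighted JISP by randomized rounding of a configuration LP. To our knowledge, it has not been improved since. It is still the bound applied in [12], for example.

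There has been much progress on the special case in which a job has one processing time and may start anywhere in one time window, on identical machines. Its ratio was lowered to about $1.551$ [17], and recently to $\frac43+\varepsilon$ [2], $\frac{17}{13}+\varepsilon$ [24] and $\frac{12}{11}+\varepsilon$ [8]. These algorithms move jobs freely inside their windows, which is not possible with arbitrary lists.

Constant-size local search for colorful independent sets in interval graphs, an equivalent form of JISP, is considered in a version of [7] and is stated there to be an approximation scheme. That statement conflicts with [22] unless P = NP; see also Theorem 5(a) below.

Our tools come from set packing. Hurkens and Schrijver [16] analyzed exchanges of constant size, and exchanges of logarithmic size were used in [5, 11, 15]. Sviridenko and Ward [23] and Cygan [10] showed how to find suitable ones in polynomial time by color coding [1]. The guarantees of these algorithms deteriorate with the size of the sets. They give no constant ratio for JISP, where one interval can meet arbitrarily many disjoint intervals. Color coding has also been applied to solve JISP exactly when the optimum is small [6].

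**Our results.** All results concern unweighted problems. The main one, Theorem 1 in Section 3, is a deterministic $(\frac32+\varepsilon)$-approximation algorithm for JISP.

The idea is to cut the time line into slots at the right endpoints of the current solution $A$. Charge an optimal interval once for each of these endpoints that it contains, and once if $A$ uses its job. There are at most $2|A|$ charges. A greedy exchange rule ensures that every interval is charged. The intervals charged only once form the edges of a graph on the slots. If this graph has noticeably more edges than nodes, then we can enlarge $A$. Otherwise, all but about $|A|$ of the optimal intervals are charged at least twice, which gives the ratio $\frac32$.

Section 3 also extends the result to unrelated machines with time windows. It further gives the ratio $3+\varepsilon$ for independent sets in $2$-interval graphs, improving the unweighted case of the $4$-approximation in [4]. Section 4 gives the ratio $\frac43+\varepsilon$ for (cyclic) $d$-distance $b$-matchings, and Section 5 contains the tight examples. The search procedure shared by the algorithms is prepared in Section 2.

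**Notation.** Throughout, $0<\varepsilon\le1$ is fixed, and the degrees of the polynomials bounding the running times may depend on it. Logarithms are to base $2$. Multigraphs may have loops, and a loop contributes two to the degree of its node. For an edge set $F$, let $V(F)$ be the set of its end nodes. For a set-valued function $f$, we write $f(X)=\bigcup_{x\in X}f(x)$.

## 2 Thin improving sets

This section describes a class of exchanges that can be searched in polynomial time, and gives two conditions under which such exchanges exist. Lemmas 1 and 2 adapt the method of Cygan [10], and Lemma 3 is a layered form of a lemma of Berman and Fürer [5]. We prove them in the form needed here.

Let $U$ be a nonempty finite set of *items* with a reflexive and symmetric *conflict* relation. A set of items is *feasible* if no two distinct members are in conflict. Fix a feasible set $A$, and let $N(e)$ be the set of members of $A$ in conflict with the item $e$. A feasible set $X$ is *improving* if $|X|>|N(X)|$. In that case $(A\setminus N(X))\cup X$ is feasible and larger than $A$.

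A *tagging* assigns a finite set $\tau(e)$ of tags to each item. We require that two items share a tag whenever they are in conflict with each other or with the same member of $A$. For a positive integer $c$, a set $X$ is *$c$-thin* if it can be split into possibly empty layers $X_1,\dots,X_L$, where $L\le c\log(2|U|)$, such that
$$|X_i|\le c,\qquad |\tau(X_i)|\le c,\qquad \tau(X_i)\cap\tau(X_j)=\emptyset\ \text{ whenever }|i-j|\ge2 .$$

**Lemma 1.** *For every fixed $c$, there is a deterministic polynomial-time algorithm that, given $U$, the conflicts, $A$ and $\tau$, either finds an improving set of size $O(\log(2|U|))$ or correctly reports that no $c$-thin improving set exists.*

*Proof.* Let $L=\lfloor c\log(2|U|)\rfloor$, $q=cL$ and $\Sigma=\tau(U)$. By [21], one can construct in time $2^{O(q)}|\Sigma|^{O(1)}$ a family of maps $h:\Sigma\to\{1,\dots,q\}$ such that every set of at most $q$ tags is mapped injectively by one of them.

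For each such $h$, build an acyclic digraph. Its nodes are the triples $(i,Y,C)$, where $0\le i\le L$, $Y$ is a set of at most $c$ items, and $C\subseteq\{1,\dots,q\}$. There is an arc from $(i-1,Y,C)$ to $(i,Y',C')$ if

- $Y\cap Y'=\emptyset$ and $Y\cup Y'$ is feasible,
- $h(\tau(Y'))\cap C=\emptyset$, and
- $C'=C\cup h(\tau(Y))$.

The length of this arc is $|Y'|-|N(Y')\setminus N(Y)|$. The digraph has polynomial size.

Consider a path from $(0,\emptyset,\emptyset)$ whose later nodes have second coordinates $X_1,\dots,X_L$. The tags of $X_i$ do not occur in $X_1,\dots,X_{i-2}$. Hence the sets $X_i$ are pairwise disjoint and their union $X$ is feasible. Moreover, $N(X_i)$ and $N(X_j)$ are disjoint for $|i-j|\ge2$. The length of the path is therefore $|X|-|N(X)|$.

Conversely, a $c$-thin improving set $X$ has at most $q$ tags. If $h$ is injective on them, then the layers of $X$ define a path of positive length. It thus suffices to compute a longest path in each digraph. ∎

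The improving sets used later come from subgraphs with more edges than nodes.

**Lemma 2.** *For all $\delta>0$ and $\Delta\ge0$, there is a constant $c$ with the following property. Let $H$ be a multigraph with $\nu\ge1$ nodes and at least $(1+\delta)\nu$ edges. Let a symmetric relation on its edges be given, in which each edge is related to at most $\Delta$ edges. Then there is an edge set $F$ with $|F|>|V(F)|$ that can be split into at most $c\log(2\nu)$ layers of size at most $c$, so that related edges lie in the same or in consecutive layers.*

*Proof.* Take a subgraph with the fewest nodes among the nonempty subgraphs having at least $1+\delta$ times as many edges as nodes. It is connected, has minimum degree at least two, and is not a cycle. Hence it is a subdivision of a connected multigraph $K$ of minimum degree at least three.

If an edge of $K$ were subdivided by $p\ge1/\delta$ nodes, then deleting these nodes would remove only $p+1\le(1+\delta)p$ edges, contrary to minimality. So each edge of $K$ stands for at most $1+1/\delta$ edges of $H$. Call two edges of $K$ related if they contain related edges. A solution for $K$ then gives one for $H$, with $\Delta$ and the layer sizes changed by a factor of at most $1+1/\delta$. We may therefore assume that $H$ is connected and has minimum degree at least three.

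If $\nu<100$, take a spanning tree and two further edges as a single layer. Otherwise, we grow connected subgraphs $H_0\subseteq H_1\subseteq\cdots$ in rounds. In round $0$, choose a tree $H_0$ with $100$ nodes. A *stub* of $H_i$ is an end of an edge outside $H_i$, located at a node added in round $i$. The tree $H_0$ has at least $300-198=102$ stubs.

Put $\lambda=3/2$ and $m_i=\lceil100\lambda^{i-1}\rceil$, and fix an integer $\beta\ge2$ with $\lambda^\beta\ge21\Delta$. In round $i\ge1$, choose $m_i$ stubs of $H_{i-1}$ whose edges are not related to any edge added in rounds $0,\dots,i-\beta$. Add these edges and their end nodes to obtain $H_i$. Stop as soon as $H_i$ has more edges than nodes.

Round $1$ can be carried out, since no stub is forbidden. Suppose that round $i\ge1$ adds $f$ edges and $v$ nodes and is not the last one. As $H_{i-1}$ is connected, $v\ge f-1$. At most $2f-m_i$ ends of the new edges lie at new nodes. Hence $v\le2f-m_i$, and so $f\ge m_i-1$. The number of stubs of $H_i$ is therefore at least
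$$3v-(2f-m_i)\ \ge\ f+m_i-3\ \ge\ 2m_i-4\ \ge\ 196\lambda^{i-1}.$$
Each $H_j$ has at most $99+m_1+\dots+m_j\le202\lambda^j$ edges. Thus at most
$$2\Delta\cdot202\lambda^{i+1-\beta}\le45\lambda^{i-1}$$
stubs are forbidden in round $i+1$. At least $151\lambda^{i-1}\ge m_{i+1}$ stubs remain, so that round can be carried out too. Since $m_i-2\le v\le\nu$, the process stops after $O(\log\nu)$ rounds.

For every node added in a round $i\ge1$, choose an edge of that round joining it to a node of round $i-1$. Together with $H_0$, these edges form a spanning tree of the final subgraph, and at least two edges of this subgraph are outside the tree. Let $F$ consist of two such edges, the tree paths from their ends to $H_0$, and the edges of $H_0$. Then $|F|=|V(F)|+1$.

The set $F$ has $99$ edges from round $0$ and at most six from each later round. The rounds of two related edges differ by less than $\beta$. Grouping every $\beta$ consecutive rounds into a layer completes the proof. ∎

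If edges are related only through common end nodes, then no bound $\Delta$ is needed. This will allow a slot to contain arbitrarily many optimal intervals.

**Lemma 3.** *For every $\delta>0$, there is a constant $c$ such that each multigraph with $\nu\ge1$ nodes and at least $(1+\delta)\nu$ edges has an edge set $F$ with $|F|>|V(F)|$ and $|F|\le c\log(2\nu)$. Moreover, $F$ can be split into nonempty layers of size at most $16$, so that edges with a common end node lie in the same or in consecutive layers.*

*Proof.* Apply Lemma 2 with the empty relation, and take an inclusion-wise minimal subset $F$ of the resulting set with $|F|>|V(F)|$. Then $F$ is connected, has minimum degree at least two, and satisfies $|F|=|V(F)|+1$. Consequently, its degrees are at most four.

A breadth-first search tree of $F$ omits two edges, and each leaf other than the root is incident to one of them. Hence every level of the tree has at most four nodes. Assign each edge to the level of its end closer to the root. The resulting layers have at most $16$ edges, and the edges at a node of level $i$ lie in layers $i-1$ and $i$. ∎

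## 3 Approximation algorithms for job interval selection

In this section, we prove the main theorem and then give two extensions.

The proof works in the following more general setting. We are given a tree $\Gamma$, and each item $e\in U$ has a nonempty subtree $I(e)$ and a job $j(e)$. Two items are in conflict if their subtrees share a node or their jobs are equal. JISP is the case in which $\Gamma$ is the path through all interval endpoints, in increasing order.

**Theorem 1.** *There is a deterministic polynomial-time $(\frac32+\varepsilon)$-approximation algorithm for the job interval selection problem. The same holds when the intervals are replaced with subtrees of a tree.*

*Proof.* Attach a new node to $\Gamma$ and make it the root. Let $\operatorname{top}(e)$ be the node of $I(e)$ closest to the root. For intervals, we attach the root at the right end, so that $\operatorname{top}(e)$ is the right endpoint.

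Let $A$ be feasible. For every $a\in A$, delete the edge between $\operatorname{top}(a)$ and its parent. We call the $|A|+1$ resulting components *slots*. One slot contains the root. Each of the others has $\operatorname{top}(a)$ as its highest node for exactly one $a\in A$, and is denoted by $\sigma(a)$. The subtrees of $A$ are disjoint, so $I(a)$ contains no deleted edge. Hence $I(a)\subseteq\sigma(a)$.

For an item $e$, define
$$k(e)=|\{a\in A:\operatorname{top}(a)\in I(e)\}|,\qquad u(e)=|\{a\in A:j(a)=j(e)\}|.$$
Let $Z(e)$ consist of the slots that meet $I(e)$, together with $\sigma(a)$ if some $a\in A$ has the job of $e$. Since $I(e)$ contains at most $k(e)$ deleted edges,
$$1\le|Z(e)|\le1+k(e)+u(e).\tag{1}$$
Furthermore,
$$a\in N(e)\quad\Longrightarrow\quad\sigma(a)\in Z(e).\tag{2}$$
Conflicting items meet a common slot or have the same job. Together with (2), this shows that $\tau(e)=Z(e)\cup\{j(e)\}$ is a tagging.

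The algorithm uses a constant $c$ depending only on $\varepsilon$, which is chosen in the proof of Claim 1.

> **Algorithm 1.** Start with $A=\emptyset$, and repeat the following, recomputing the slots after each change.
>
> 1. If some item $e$ has $k(e)=u(e)=0$, then $Z(e)$ consists of one slot. If this is the slot of the root, add $e$ to $A$. If it is $\sigma(a)$, replace $a$ with $e$.
> 2. If there is no such item, run the algorithm of Lemma 1. If it finds an improving set $X$, replace $A$ with $(A\setminus N(X))\cup X$. Otherwise, stop.

By (2), Step 1 preserves feasibility. When it replaces $a$ with $e$, the node $\operatorname{top}(e)$ lies in $\sigma(a)$ and differs from $\operatorname{top}(a)$, so it is farther from the root. Hence every change increases the pair
$$\Bigl(|A|,\ \sum_{a\in A}\operatorname{depth}(\operatorname{top}(a))\Bigr)$$
lexicographically, and the running time is polynomial.

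From now on, let $A$ be the final set and let $O$ be an optimal solution. The members of $O$ have disjoint subtrees and distinct jobs, so
$$\sum_{o\in O}k(o)\le|A|\qquad\text{and}\qquad\sum_{o\in O}u(o)\le|A|.$$
Step 1 does not apply, so $k(o)+u(o)\ge1$ for all $o\in O$. Let $O_1$ be the set of those $o\in O$ for which equality holds. Adding the two inequalities gives
$$2|O|-|O_1|\le2|A|.\tag{3}$$

**Claim 1.** *If $c$ is large enough in terms of $\varepsilon$, then $|O_1|<(1+\varepsilon)(|A|+1)$.*

*Proof of the claim.* By (1), each $o\in O_1$ can be viewed as an edge or a loop whose set of end nodes is $Z(o)$. This defines a multigraph on the $|A|+1$ slots. Suppose that the inequality fails, and let $F\subseteq O_1$ be given by Lemma 3 with $\delta=\varepsilon$.

The set $F$ is feasible, being a subset of $O$. By (2),
$$|N(F)|\le|Z(F)|=|V(F)|<|F|,$$
so $F$ is improving. Its members have distinct jobs, so two of them share a tag only if they share an end node. Each layer has at most $16$ items and $48$ tags, and there are $O_\varepsilon(\log(2|U|))$ layers. Thus $F$ is $c$-thin for a constant $c$ depending only on $\varepsilon$. With this $c$, the algorithm would not have stopped. ∎

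By (3) and Claim 1,
$$|O|\le\Bigl(\frac32+\frac\varepsilon2\Bigr)|A|+1.$$
If $|A|\ge2/\varepsilon$, then the right-hand side is at most $(\frac32+\varepsilon)|A|$, and we output $A$. Otherwise, (3) gives $|O|\le2|A|<4/\varepsilon$, and we find an optimal solution by enumeration. ∎

**Remark 1.** If a job $s$ may be selected up to $b(s)$ times, replace it with $b(s)$ copies that have the same list. We may assume here that $b(s)$ does not exceed the length of the list. Hence Theorem 1 covers non-cyclic distance $b$-matchings with edge-dependent distances, provided that $b=\infty$ on $T$.

**Remark 2.** Chordal graphs are the intersection graphs of subtrees of a tree, and a representation can be found in polynomial time [14]. Theorem 1 therefore gives the ratio $\frac32+\varepsilon$ for the largest independent set with distinct colors in a node-colored chordal graph. The same ratio follows for the largest induced $q$-colorable subgraph of a chordal graph, with $q$ part of the input. For this, take $q$ disjoint copies of the graph and let the copies of each node form a job.

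### 3.1 Time windows and unrelated machines

In *throughput maximization on unrelated machines*, each of $n$ jobs has a list of options. An option consists of a machine, a time window and a positive processing time, with all numbers given as integers in binary. We want to process as many jobs as possible without preemption, each according to one of its options. A machine handles one job at a time.

There may be exponentially many start times, so a discretization step is needed before Theorem 1 can be applied.

**Theorem 2.** *There is a deterministic polynomial-time $(\frac32+\varepsilon)$-approximation algorithm for throughput maximization on unrelated machines, where the number of machines is part of the input.*

*Proof.* Let $B$ be the set of all window endpoints and $P$ the set of all processing times. An *anchor* is a number $z+ip$ with $z\in B$, $p\in P$ and $i\in\{0,\dots,n\}$. Fix an integer $q\ge3$. A *candidate* is the sum of an anchor and fewer than $2q$ members of $P$, with repetitions allowed. There are polynomially many candidates.

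We show that some schedule with at least $(1-2/q)\mathrm{OPT}$ jobs uses only candidates as start times. The theorem then follows by taking $q$ large, placing the time lines of the machines one after the other, and applying Theorem 1 with $\varepsilon/2$. An execution during $[x,x+p)$ is represented by the interval $[x,x+p-1]$.

Consider one machine in an optimal schedule. The points of $B$ divide time into *cells*. Call a job *crossing* if a point of $B$ lies in the interior of its execution interval, and *inner* otherwise. An inner job lies in one cell, and its window contains that cell. Call a cell *open* if its left end is not in the interior of any execution interval.

First, make every cell with at least $q$ inner jobs open by deleting at most one crossing job. Over all machines, this loses at most $\mathrm{OPT}/q$ jobs. Then, in every open cell, process the inner jobs from the left end without idle time, in non-decreasing order of length.

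Such a job of length $p$ starts at most $(n-1)p$ after the left end of its cell. Hence the closure of its execution interval contains an anchor, and the same is true for every crossing job. The remaining jobs are inner jobs of cells that are not open. Each such cell has fewer than $q$ inner jobs, and they directly follow a crossing job. Therefore, among any $q$ consecutive jobs, one contains an anchor.

Split the jobs of the machine into consecutive groups of $q$, and delete a job containing an anchor from each full group. This again loses at most $\mathrm{OPT}/q$ jobs in total. The deleted jobs separate the others into runs of fewer than $2q$ jobs.

Finally, start each job as early as allowed by its window, by the previous job of its run, and by the anchor of the deleted job preceding the run. No job moves to the right, so the schedule remains feasible. Every start time is now a candidate. ∎

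### 3.2 Pairs of intervals

A *$2$-interval* is the union of at most two closed intervals. These arise when distance constraints are imposed on both node classes, a generalization proposed in [18, 19]. Each edge then occupies an interval on the time lines of both of its ends.

**Theorem 3.** *There is a deterministic polynomial-time $(3+\varepsilon)$-approximation algorithm for finding a largest pairwise disjoint subfamily of a given family of $2$-intervals.*

*Proof.* The items are the $2$-intervals, and intersecting items are in conflict. By merging, we may assume that the intervals forming an item are disjoint.

Given a feasible set $A$, let $r_1<\dots<r_h$ be the right endpoints of its intervals, where $h\le2|A|$. Cut the line into the pieces $(-\infty,r_1],(r_1,r_2],\dots,(r_h,\infty)$. Each piece except the last contains exactly one interval of $A$. Let the slot of $a\in A$ be the union of the pieces containing its intervals, and let the last piece be one more slot. Letting $\tau(e)$ be the set of slots that meet $e$ defines a tagging. Starting from $A=\emptyset$, apply Lemma 1 until it finds no improving set.

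At most $2|A|$ members of an optimal solution $O$ contain one of the points $r_i$. Each of the others meets at most two slots, so they form a multigraph on the $|A|+1$ slots. Suppose that it has at least $(1+\varepsilon/2)(|A|+1)$ edges. Then the set $F$ given by Lemma 3 satisfies $|N(F)|\le|V(F)|<|F|$, and it is $c$-thin for a constant $c$ depending only on $\varepsilon$. With this $c$, the algorithm would not have stopped.

Hence $|O|\le(3+\varepsilon/2)|A|+2$. If $|A|\ge4/\varepsilon$, this proves the ratio. Otherwise, $|O|$ is bounded by a constant, and we use enumeration. ∎

## 4 (Cyclic) $d$-distance $b$-matchings

This section shows that uniform distances allow a better ratio, even with degree bounds on $T$ and in the cyclic case.

An edge can be blocked through its two degree bounds and through two nearby edges. We first show that three conflicts per edge suffice when a solution is compared with the optimum, in the spirit of exchange systems [13]. We then use the peeling argument of [10, 11, 16].

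**Theorem 4.** *There is a deterministic polynomial-time $(\frac43+\varepsilon)$-approximation algorithm for the unweighted (cyclic) $d$-distance $b$-matching problem, where $d$ and $b$ are part of the input.*

*Proof.* In the cyclic case, distances between indices are understood cyclically. Call the edges $s_it$ and $s_jt$ *close* if the distance between $i$ and $j$ is less than $d$. In particular, each edge is close to itself. Any edge is close to at most two edges of a $d$-distance $b$-matching.

We may assume that $b(v)$ is at most the degree of $v$. Give each node $v$ a set of $b(v)$ *tokens*. An item is an edge $st$ together with one token of $s$ and one token of $t$. Two items are in conflict if they share a token or their edges are close. The feasible sets are exactly the $d$-distance $b$-matchings equipped with distinct tokens. Every item is in conflict with at most four members of a feasible set.

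Split $\{1,\dots,n\}$ into consecutive blocks of length $d$, the last one possibly shorter. Given a feasible set $A$, let the tags of an item $e$ with edge $s_it$ be

- its two tokens,
- the pairs $(t,Q)$, where $Q$ is a block containing an index at distance less than $d$ from $i$, and
- the members of $N(e)$.

This is a tagging. At most four blocks occur for an item, so it has at most ten tags. The indices at distance less than $d$ from a block form a (cyclic) interval with at most $3d-2$ elements. Hence a tag $(t,Q)$ belongs to at most three members of a feasible set. A tag of any kind belongs to at most four.

The algorithm starts from $A=\emptyset$ and applies Lemma 1 until it finds no improving set. Let $M^*$ be an optimal $d$-distance $b$-matching. It suffices to show that if $|M^*|>(\frac43+\varepsilon)|A|$, then there is a $c$-thin improving set, where $c$ depends only on $\varepsilon$.

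**Claim 2.** *The edges of $M^*$ can be equipped with distinct tokens so that each $a\in A$ is in conflict with at most three members of the resulting feasible set $O$.*

*Proof of the claim.* Distribute the tokens of $S$ arbitrarily. They cause at most one conflict for each $a$.

Fix $t\in T$, and consider the bipartite closeness graph between the items of $A$ at $t$ and the edges of $M^*$ at $t$. Its components are paths and even cycles, so it has a matching that covers every node of degree two. Give each matched edge of $M^*$ the $t$-token of its partner. Give the remaining edges of $M^*$ at $t$ distinct tokens among those not yet assigned in $M^*$.

A matched item $a$ is close to at most two edges of $M^*$, and its $t$-token is held by one of them. An unmatched item is close to at most one edge of $M^*$, and shares its $t$-token with at most one. In both cases, at most two conflicts arise at $t$. ∎

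Consider the bipartite conflict graph between $A$ and $O$, in which a common item appears on both sides. Its degrees are at most four, and at most three on the side of $A$.

Put $A_0=A$ and $O_0=O$. Given $A_i$ and $O_i$, the *$i$-degree* of $o\in O_i$ is $|N(o)\cap A_i|$. Let $B_i$ be the set of those $a\in A_i$ for which some $o\in O_i$ satisfies $N(o)\cap A_i=\{a\}$, and let $\mu(a)$ be one such $o$. Set
$$A_{i+1}=A_i\setminus B_i,\qquad O_{i+1}=O_i\setminus\mu(B_i).$$
The map $\mu$ is injective, so $|O_i|-|A_i|=|O|-|A|$ for all $i$. We use this construction for $i\le h=\lceil1/\varepsilon\rceil$.

For $o\in O_i$, let $W_i(o)$ be the smallest set $W$ that contains $o$ and contains $\mu(a)$ for every $a\in N(W)\setminus A_i$. If $a\in B_j$, then
$$N(\mu(a))\subseteq\{a\}\cup B_0\cup\dots\cup B_{j-1}.$$
This has two consequences.

First, all members of $W_i(o)$ are within distance $2i$ of $o$ in the conflict graph. Hence there is a constant $g=g(\varepsilon)$ such that, for each $i\le h$, the sets $W_i(o)$ have size at most $g$ and each item lies in at most $g$ of them.

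Second, let $X\subseteq O_i$ and $W=W_i(X)$. Then $N(W)\cap A_i=N(X)\cap A_i$, and $\mu$ is a bijection from $N(W)\setminus A_i$ to $W\setminus X$. Therefore
$$|W|-|N(W)|=|X|-|N(X)\cap A_i|.\tag{4}$$

If some $o\in O_i$ with $i\le h$ has $i$-degree zero, then $W_i(o)$ is improving by (4), and it is thin with a single layer. Assume that there is no such item. Then, for $i<h$, exactly $|B_i|$ items have $i$-degree one, because any further one would have $(i+1)$-degree zero.

The sets $B_0,\dots,B_{h-1}$ are disjoint, so we can fix $i<h$ with $|B_i|\le\varepsilon|A|$. Let $D$ be the set of items of $i$-degree two. Counting the edges between $A_i$ and $O_i$ gives
$$3|O_i|-2|B_i|-|D|\le3|A_i|.$$
Hence
$$|D|\ \ge\ 3(|O|-|A|)-2\varepsilon|A|\ >\ (1+\varepsilon)|A|\ \ge\ (1+\varepsilon)|A_i|.$$

View each $o\in D$ as an edge joining its two neighbors in $A_i$. Call $o$ and $o'$ related if $\tau(W_i(o))$ and $\tau(W_i(o'))$ intersect. Each edge is related to at most $40g^2$ edges. Lemma 2 gives a set $F\subseteq D$ with $|F|>|N(F)\cap A_i|$ and layers $F_1,\dots,F_L$.

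By (4), the set $W_i(F)\subseteq O$ is improving. Put each of its items in the first layer $\ell$ for which it belongs to $W_i(F_\ell)$. There are $O_\varepsilon(\log(2|U|))$ layers, and each has a bounded number of items and tags. Layers whose indices differ by at least two share no tag. Thus $W_i(F)$ is $c$-thin for a constant $c$ depending only on $\varepsilon$. ∎

## 5 Tight examples

We return to JISP. This section shows that the size of the exchanges in Algorithm 1 cannot be bounded by a constant, and that even much larger exchanges would not improve its ratio.

Call a feasible set $A$ *$q$-stable* if $|N(X)|>|X|$ for every nonempty feasible $X\subseteq U\setminus A$ with $|X|\le q$. In other words, every exchange that brings in at most $q$ new intervals makes $A$ smaller.

**Theorem 5.** *For every $\varepsilon>0$, the following hold.*

*(a) For every $q$, some instance of JISP has a $q$-stable set $A$ with $\mathrm{OPT}\ge(2-\varepsilon)|A|$.*

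*(b) For some $\gamma>0$, there are arbitrarily large instances of JISP that have a $|U|^\gamma$-stable set $A$ with $\mathrm{OPT}\ge(\frac32-\varepsilon)|A|$.*

*Proof.* Fix an integer $m\ge2/\varepsilon$. There are $\kappa>0$ and arbitrarily large finite groups $\Lambda$ with elements $g_1,\dots,g_{2m}$ such that no nonempty reduced word of length less than $\kappa\log|\Lambda|$ in them equals the identity. Following Margulis [20], one obtains them by reducing the generators of a free subgroup of $SL_2(\mathbb Z)$ modulo a large prime.

Both instances consist of *rows* placed on disjoint parts of the time line. In its own coordinates, every row contains the intervals $a_i=[6i,6i+4]$ for $1\le i\le m$. Over all rows, these intervals have distinct jobs and form $A$. A row may also contain the intervals
$$x_i=[6i+1,6i+3]\quad(1\le i\le m),\qquad y_i=[6i+4,6i+6]\quad(1\le i<m).$$
These will have distinct jobs too, and they form a feasible set $O$.

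(a) Take a row $R_g$ with all the intervals $x_i,y_i$ for each $g\in\Lambda$. Each $y_i$ has a job of its own. The interval $x_i$ of $R_g$ has the job of $a_i$ in $R_{gg_i}$. Then $|O|=(2-1/m)|A|$.

Consider the bipartite conflict graph between $A$ and $O$. Within a row, its edges form a tree. A cycle must therefore use edges that come from equal jobs, and these spell a nonempty reduced word equal to the identity. So the girth is at least $\kappa\log|\Lambda|$.

Every member of $O$ has degree two. For large $\Lambda$, a nonempty set $X\subseteq O$ with $|X|\le q$ spans a forest together with $N(X)$. Hence $2|X|<|X|+|N(X)|$, as required.

(b) Take two rows $P_g$ and $R_g$ for each $g\in\Lambda$. The row $P_g$ contains the intervals $y_i$, with jobs of their own, and no $x_i$. The row $R_g$ contains all the intervals $x_i,y_i$. Its $x_i$ has the job of $a_i$ in $P_{gg_i}$, and its $y_i$ has the job of $a_i$ in $R_{gg_{m+i}}$. Then $|O|=(\frac32-\frac1m)|A|$. As before, the conflict graph has girth at least $\kappa\log|\Lambda|$.

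The intervals $y_i$ of the rows $R_g$ have degree three, and the other members of $O$ have degree two. Deleting the former leaves trees with $4m-1$ nodes, each consisting of a row $P_g$ with $m$ pendant paths.

Suppose that a nonempty $X\subseteq O$ satisfies $|N(X)|\le|X|$. By passing to a component, we may assume that the subgraph $H$ on $X\cup N(X)$ is connected. Let $X$ have $p$ members of degree three. Then
$$|E(H)|=2|X|+p\ge|V(H)|+p.$$
In particular, $H$ is not a tree, so $p\ge1$. Deleting these $p$ members leaves at most $3p$ components, so $|V(H)|\le12mp$. Therefore $|E(H)|\ge(1+\frac1{12m})|V(H)|$.

By Lemma 3, $H$ contains a cycle of length $O_m(\log(4|X|))$. Since $|U|\le5m|\Lambda|$, comparison with the girth gives $|X|>|U|^\gamma$ for some $\gamma=\gamma(m)>0$ and all sufficiently large $\Lambda$. ∎

Algorithm 1 may build the set $A$ of part (b) from left to right by Step 1. On a large enough instance, it then stops. So its ratio is not better than $\frac32$ for any choice of $c$.

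## 6 Open questions

Can JISP be approximated within a factor smaller than $\frac32$? By Theorem 5(b), enlarging the exchanges to polylogarithmic size is not enough. A natural target is $\frac43+\varepsilon$, the ratio obtained here for uniform distances.

Our proofs count intervals and do not extend to weights. Does the ratio $\frac32+\varepsilon$ also hold for weighted JISP?

The degree of the polynomial in Theorem 1 grows as $\varepsilon$ decreases. We do not know whether the same ratio can be achieved in time $f(\varepsilon)|U|^{O(1)}$.

Finally, the jobs define a partition matroid on the intervals. It would be interesting to extend Theorem 1 to arbitrary matroids.

## References

1. N. Alon, R. Yuster, U. Zwick. Color-coding. *J. ACM* 42 (1995), 844–856.
2. A. Armbruster, F. Grandoni, A. Tinguely, A. Wiese. Improved approximation algorithms for non-preemptive throughput maximization. arXiv:2603.29451, 2026.
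3. A. Bar-Noy, S. Guha, J. Naor, B. Schieber. Approximating the throughput of multiple machines in real-time scheduling. *SIAM J. Comput.* 31 (2001), 331–352.
4. R. Bar-Yehuda, M. M. Halldórsson, J. Naor, H. Shachnai, I. Shapira. Scheduling split intervals. *SIAM J. Comput.* 36 (2006), 1–15.
5. P. Berman, M. Fürer. Approximating maximum independent set in bounded degree graphs. *Proc. SODA*, 1994.
6. R. van Bevern, M. Mnich, R. Niedermeier, M. Weller. Interval scheduling and colorful independent sets. *J. Scheduling* 18 (2015), 449–469.
7. S. Bhore, J.-H. Haunert, F. Klute, G. Li, M. Nöllenburg. Balanced independent and dominating sets on colored interval graphs. arXiv:2003.05289, 2020.
8. M. Cherniavskii, M. Koshelev, A. Kupavskii, S. Moiseev, F. Ozhegov, A. Shekhovtsov. A $(12/11+\varepsilon)$-approximation for nonpreemptive throughput maximization. arXiv:2611.24201, 2026.
9. J. Chuzhoy, R. Ostrovsky, Y. Rabani. Approximation algorithms for the job interval selection problem and related scheduling problems. *Math. Oper. Res.* 31 (2006), 730–738. Preliminary version in *Proc. FOCS*, 2001.
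10. M. Cygan. Improved approximation for 3-dimensional matching via bounded pathwidth local search. *Proc. FOCS*, 2013. arXiv:1304.1424.
11. M. Cygan, F. Grandoni, M. Mastrolilli. How to sell hyperedges: the hypermatching assignment problem. *Proc. SODA*, 2013.
12. R. Dondi, M. M. Hosseinzadeh, A. Miclăuş, A. Popa, V. Tutunaru. Maximum letter-duplicated and longest run subsequences: algorithms, approximation, and interval-selection connections. arXiv:2611.35916, 2026.
13. M. Feldman, J. Naor, R. Schwartz, J. Ward. Improved approximations for $k$-exchange systems. *Proc. ESA*, 2011.
14. F. Gavril. The intersection graphs of subtrees in trees are exactly the chordal graphs. *J. Combin. Theory Ser. B* 16 (1974), 47–56.
15. M. M. Halldórsson. Approximating discrete collections via local improvements. *Proc. SODA*, 1995.
16. C. A. J. Hurkens, A. Schrijver. On the size of systems of sets every $t$ of which have an SDR, with an application to the worst-case ratio of heuristics for packing problems. *SIAM J. Discrete Math.* 2 (1989), 68–72.
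17. S. Im, S. Li, B. Moseley. Breaking $1-1/e$ barrier for nonpreemptive throughput maximization. *SIAM J. Discrete Math.* 34 (2020).
18. P. Madarasi. Matchings under distance constraints I. arXiv:1911.12432.
19. P. Madarasi. Matchings under distance constraints II. arXiv:2301.08988.
20. G. A. Margulis. Explicit constructions of graphs without short cycles and low density codes. *Combinatorica* 2 (1982), 71–78.
21. M. Naor, L. J. Schulman, A. Srinivasan. Splitters and near-optimal derandomization. *Proc. FOCS*, 1995.
22. F. C. R. Spieksma. On the approximability of an interval scheduling problem. *J. Scheduling* 2 (1999), 215–227.
23. M. Sviridenko, J. Ward. Large neighborhood local search for the maximum set packing problem. *Proc. ICALP*, 2013.
24. W. Tong, Y. Xu. Coordinating boundaries: improved approximation algorithms for unweighted non-preemptive throughput maximization. arXiv:2610.34656, 2026.
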